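\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ft}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title[Stable solutions to fractional Allen--Cahn equations]{The De Giorgi Conjectures for Fractional Allen--Cahn Equations with $1/2<s<1$}
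\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $1/2<s<1$ and $d\le7$, we prove that the stable solutions to
$$(-\Delta)^su=u-u^3,\qquad |u|\le1\quad\text{in }\R^d$$
are $1$-D. No growth of the energy is assumed, and general double well potentials are allowed. It follows that monotone solutions are $1$-D for $d\le8$, without any condition on their limits. The main new tool is an entropy inequality for a diffusion on the interface.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Nonlocal De Giorgi Conjectures}
Let $K(z)=C(d,s)|z|^{-d-2s}$ be the kernel of the operator $(-\Delta)^s$ with symbol $|\xi|^{2s}$. We are concerned with
\begin{equation}\label{AC}
(-\Delta)^su+F'(u)=0,\qquad |u|\le1\quad\text{in }\R^d.
\end{equation}
The potential $F\in C^{2,\alpha}([-1,1])$ is always assumed to be positive in $(-1,1)$ and to satisfy
$$F(\pm1)=F'(\pm1)=0,\qquad F''(\pm1)>0,\qquad F''<0\ \text{ at the critical points in }(-1,1).$$
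The model case is $F(u)=(1-u^2)^2/4$. A solution is \emph{stable} if
$$Q(\varphi):=\int_{\R^d}\big(\varphi(-\Delta)^s\varphi+F''(u)\varphi^2\big)\ge0\qquad\text{for all }\varphi\in C^2_c(\R^d).$$
For $d=1$ there is a unique increasing solution $g$ with $g(0)=0$ and $g(\pm\infty)=\pm1$, and $g'>0$; see \cite{CY15}. We call $g(e\cdot x-c)$, with $|e|=1$, a \emph{layer}. The following two problems are Conjectures 1 and 3 in Gui and Li \cite{GL}.

\begin{conjecture}\label{c1}
Stable solutions to \eqref{AC} are $1$-D if $d\le7$.
\end{conjecture}

\begin{conjecture}\label{c2}
Solutions to \eqref{AC} with $\partial_{x_d}u>0$ are $1$-D if $d\le8$.
\end{conjecture}

\subsection{Background}
For $s=1$, Conjecture \ref{c2} is the original question of De Giorgi. It was answered for $d=2,3$ in \cite{GG,AC}, and by Savin \cite{Sa09} for $d\le8$ when $u\to\pm1$ as $x_d\to\pm\infty$. The statement fails for $d\ge9$ \cite{dKW}. Several preprints of 2026 treat stable solutions with $s=1$. The case $d=3$ is in \cite{CFFFS,L1}, the case $d\le7$ with energy growth $R^{d-1}$ is in \cite{L2}, and \cite{OAI} treats $d\le7$ without this hypothesis.

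For $1/2<s<1$ the interfaces are still governed by the classical perimeter \cite{SV12}. However, two interfaces at distance $r$ now attract each other with a force $r^{-2s}$, which is no longer exponentially small. Moreover, Modica's pointwise inequality is not available.

\subsection{Previous Results on Conjectures \ref{c1} and \ref{c2}}
Conjecture \ref{c1} holds for $d=2$ and all $s$ \cite{CSM,CY15,SiV}, and for $d=3$, $s=1/2$ \cite{FS}. For $s<1/2$ it reduces to the flatness of stable nonlocal minimal cones \cite{CCS}. In this way it is known for $s$ slightly below $1/2$ when $d=3$ \cite{CCS}, $d=4$ \cite{CDSV} and $d\le7$ \cite{DSTV}, and for small $s$ when $d=3$ \cite{Ts}.

For $1/2<s<1$, Conjecture \ref{c2} was proved for $d=3$ in \cite{CC}. Savin \cite{Sa16} classified minimizers for $d\le7$, and monotone solutions with limits $\pm1$ for $d\le8$. For stable solutions, Gui and Li \cite{GL} adapted the BV scheme of \cite{CSV,FS}. They bounded $\int_{B_R}|\nabla u|$ by $CR^{d+2s-2}\log R$ and recovered the case $d=2$.

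\subsection{Our Contribution}
We prove both conjectures in the whole range $1/2<s<1$.

\begin{theorem}\label{main}
Let $1/2<s<1$ and $d\le7$. Every stable solution to \eqref{AC} is a layer or one of the constants $\pm1$.
\end{theorem}

\begin{theorem}\label{mono}
Let $1/2<s<1$ and $d\le8$. Every solution to \eqref{AC} with $\partial_{x_d}u>0$ is a layer.
\end{theorem}

Adding variables preserves stability, so we assume $d\ge3$. From now on
$$m=d-1,\qquad\sigma=2s-1,\qquad\beta=\frac2{2s+1},\qquad\gamma=1-\beta .$$
Note that $0<\gamma<\min\{\sigma,1/3\}$.

The first step replaces the solution by a hypersurface. We write $A$ for the second fundamental form, $H=\Delta_\Sigma x$ for the mean curvature vector, and $|\Sigma\cap B|$ for area.

\begin{proposition}\label{model}
Let $u$ be a stable solution which is neither constant nor a layer. Then there are a nonempty, smooth, properly embedded hypersurface $\Sigma\subset\R^d$ without boundary and a $1$-Lipschitz function $\varrho\ge1$ with the following properties.
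\begin{itemize}
\item[(i)] For $x\in\Sigma$, the set $\Sigma\cap B_{c\varrho(x)}(x)$ is a single graph of small slope. Moreover $|A|\le C/\varrho$ and $|H|\le C\varrho^{-2s}$.
\item[(ii)] For $x\in\Sigma$ and $r>0$, we have $cr^m\le|\Sigma\cap B_r(x)|\le Cr^m(1+r)^\gamma$.
\item[(iii)] For $\ell\ge C$ put $J_\ell(x,y)=(|x-y|+\varrho(x)+\varrho(y))^{-d-2s}\mathbf 1_{|x-y|\le\ell}$ and
$$b_\ell^2(x)=|A|^2+\varrho^{-1-2s}+\ell^{-1-2s}+\int_\Sigma J_\ell(x,y)\,dy.$$
Then $\int_\Sigma b_\ell^2\varphi^2\le C\mathcal D_\ell(\varphi)$ for all $0\le\varphi\in C_c^1(\Sigma)$, where
$$\mathcal D_\ell(\varphi)=\int_\Sigma|\nabla\varphi|^2+\iint_{\Sigma\times\Sigma}J_\ell(x,y)(\varphi(x)-\varphi(y))^2+\ell^{-1-2s}\int_\Sigma\varphi^2.$$
\end{itemize}
\end{proposition}

The second step is purely geometric.

\begin{proposition}\label{area}
If $\Sigma$ satisfies {\rm(i)--(iii)}, then $\sup_{x,r}r^{-m}|\Sigma\cap B_r(x)|<\infty$.
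\end{proposition}

Here is the idea. By (iii), sheets which extend over a length $R$ are typically at least $R^\beta$ apart. We start a diffusion on $\Sigma$ in a ball containing about $e^N$ sheets. At later times we count the sheets within distance $a$ of the particle, by comparing the entropy of its law with the entropy of a Gaussian blur of width $a$. After averaging in $da/a$, this count cannot decrease quickly (Lemma \ref{entropy}). So for large $N$ the sheets cannot separate as fast as stability demands. For $s=1$, the corresponding step in \cite{OAI} uses instead a penalized reach and a fourth moment of the curvature.

In the last step, blow-downs are shown to be hyperplanes, following the strategy of \cite{TW}. A multiple hyperplane produces a stable solution to a Toda-type system with power interaction, and Hardy's inequality excludes it. Such systems appear for nonlocal minimal surfaces in \cite{DdPW}, and their use for rigidity goes back to \cite{WW,CDSV}; see also \cite{DSTV}. Only this step requires $d\le7$.

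\subsection{Outline}
Section 2 collects consequences of stability. Propositions \ref{model} and \ref{area} are proved in Sections 3 and 4, and Theorem \ref{main} in Section 5. The appendix contains the proof of Theorem \ref{mono}.

\section{Consequences of stability}

In Sections 2 and 3, $u$ is a stable solution, and the constants in $\lesssim$ depend only on $d,s,F$ unless we say otherwise. Solutions are bounded in $C^{2,\alpha'}(\R^d)$ \cite{CY14}, so the stable ones form a compact family in $C^2_{\rm loc}$. Fix $\delta_0\in(0,1/2)$ and $c_0>0$ such that $F''(t)\ge c_0$ for $|t|\ge1-\delta_0$. We set
$$\LL=(-\Delta)^s,\quad V=\nabla u,\quad\nu=V/|V|,\quad\mu=|V|\,dx,\quad\T=\{|u|\le1-\delta_0\},\quad D=\dist(\cdot,\T).$$

\subsection{Linear estimates and the stress tensor}
The Green function $G>0$ of $\LL+c_0$ belongs to $W^{1,1}$, because $2s>1$. Both $G$ and $\nabla G$ are $O(|x|^{-d-2s})$ at infinity. Let $\LL\psi+c(x)\psi=0$ with $\psi$ and $c$ bounded. Iterating $\psi=G*((c_0-c)\psi)$ gives
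\begin{equation}\label{int}
|\psi(x)|+|\nabla\psi(x)|\lesssim\int|\psi(y)|(1+|x-y|)^{-d-2s}dy.
\end{equation}
If $c\ge c_0$ outside a set $\mathcal N$, Kato's inequality gives
\begin{equation}\label{kato}
\psi_\pm\lesssim G*(\psi_\pm\mathbf 1_{\mathcal N}).
\end{equation}
We apply these to $V$ and to $1\mp u$, and obtain
\begin{equation}\label{decay}
|V|\lesssim G*\mathbf 1_\T,\quad 1-|u|+|V|+|\nabla V|\lesssim(1+D)^{-2s},\quad\mu(B_r)\lesssim|\T\cap B_{2r}|+r^{m-\sigma}.
\end{equation}

Let $U(x,t)$ be the extension of $u$ \cite{CS}, so that $-d_s\lim_{t\to0}t^{-\sigma}U_t=\LL u$ with $d_s>0$. Define on $\R^d$
$$\bS=d_s\int_0^\infty t^{-\sigma}\nabla_xU\otimes\nabla_xU\,dt,\qquad \mathfrak e=\frac{d_s}2\int_0^\infty t^{-\sigma}|\nabla U|^2dt+F(u),$$
$$w=\tr\bS,\qquad\xi=\mathfrak e-w,\qquad\bT=\mathfrak e I-\bS,\qquad(\curl\bS)_{ijk}=\partial_k\bS_{ij}-\partial_j\bS_{ik}.$$
An integration by parts in $t$ gives
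\begin{equation}\label{stress}
\dv\bT=(\LL u+F'(u))\nabla u=0,\qquad\text{hence}\qquad|\nabla\xi|\lesssim|\curl\bS|.
\end{equation}
For the layer $g(x_d)$ we put $c_*=\int_\R w\,dx_d$. The Poisson formula and \eqref{decay} give
\begin{equation}\label{ext}
|\nabla U|\lesssim(1+D+t)^{-1},\qquad\mathfrak e\lesssim(1+D)^{-2s}.
\end{equation}
Cutting off $u$ outside $B_{2R}$, we see that $\nabla U(\cdot,t)$ for $t\le R$, and $\LL u$, have $L^1(B_R)$ norm $\lesssim\mu(B_{2R})+R^m$. Also $F(u)\lesssim|\LL u|^2$ outside $\T$. Together with \eqref{kato} and \eqref{ext}, this yields, for $1\le L\le R$,
\begin{equation}\label{tail}
\int_{B_R}w\lesssim\mu(B_{2R})+R^m,\qquad\int_{B_R\cap\{D\ge L\}}(\mathfrak e+|V|)\lesssim L^{-\sigma}\big(\mu(B_{2R})+R^m\big).
\end{equation}

\subsection{Stability inequalities}
Put $\mathsf d(x,y)=|V(x)||V(y)|-V(x)\cdot V(y)\ge0$. Let $K_\ell(z)=K(z)\chi(|z|/\ell)$, where $\chi$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
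$$\omega_\ell(x)=\int\mathsf d(x,y)K_\ell(x-y)\,dy,\qquad\omega=\omega_\infty.$$
We also regard $\omega_\ell$ as a measure. The next lemma gives three forms of the Sternberg--Zumbrun inequality; compare \cite{SZ,SiV}.

\begin{lemma}
For compactly supported Lipschitz $\eta\ge0$ and $1\le\ell\le\infty$,
\begin{gather}
\iint\eta(x)\eta(y)\mathsf d(x,y)K(x-y)\le\int w|\nabla\eta|^2,\label{S1}\\
\int\eta^2\frac{|\curl\bS|^2}{2w}\le\int w|\nabla\eta|^2,\label{S2}\\
\int\eta^2\omega_\ell\lesssim\iint(\eta(x)-\eta(y))^2K_\ell(x-y)\,d\mu\,d\mu+\ell^{-1-2s}\int\eta^2d\mu.\label{S3}
\end{gather}
\end{lemma}

\begin{proof}
Testing the linearized equation with $\eta^2\nabla_xU$ gives
$$d_s\iint t^{-\sigma}|\nabla(\eta\nabla_xU)|^2+\int F''(u)\eta^2|V|^2=\int w|\nabla\eta|^2.$$
The left side is at least $\sum_iQ(\eta V_i)$, and this sum equals $Q(\eta|V|)$ plus the left side of \eqref{S1}. This proves \eqref{S1}. Using $\eta|\nabla_xU|$ as an extension of $\eta|V|$, we find
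$$d_s\iint t^{-\sigma}\eta^2\big(|D_x^2U|^2-|\nabla_x|\nabla_xU||^2\big)\le\int w|\nabla\eta|^2.$$
The bracket equals $\sum_{ijk}(U_{ik}U_j-U_{ij}U_k)^2/(2|\nabla_xU|^2)$. So \eqref{S2} follows from the Cauchy--Schwarz inequality in $t$. Finally, $F''(u)V=-\LL V$ gives
$$Q(\eta|V|)=\iint\Big(\frac{\eta(x)^2+\eta(y)^2}2V(x)\cdot V(y)-\eta(x)\eta(y)|V(x)||V(y)|\Big)K(x-y).$$
The part with kernel $K_\ell$ equals $\frac12\iint(\eta(x)-\eta(y))^2K_\ell\,d\mu\,d\mu-\int\eta^2\omega_\ell$. The rest is at most $\int\eta^2V\cdot(\nabla(K-K_\ell)*u)\lesssim\ell^{-1-2s}\int\eta^2d\mu$.
\end{proof}

We now use the BV argument of \cite{CSV,FS,GL} on cubes of side $R^\beta$.

\begin{lemma}\label{rough}
For $R\ge1$, we have $\mu(B_R)\lesssim R^{m+\gamma}$ and $\omega(B_R)\lesssim R^{-2}\mu(B_{2R})$. Moreover $\int|x-y|^2K(x-y)\,d\mu(y)\lesssim1$ for every $x$.
\end{lemma}

\begin{proof}
Let $M=\sup_xR^{-m}\mu(B_R(x))$. On a cube $\mathcal C$ of side $r=R^\beta$ we have $|\int_{\mathcal C}V|\lesssim r^m$, and so
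$$\mu(\mathcal C)^2\lesssim r^{2m}+r^{d+2s}\iint_{\mathcal C\times\mathcal C}\mathsf d\,K.$$
Sum over the cubes meeting a ball of radius $R$, and use Cauchy--Schwarz, \eqref{S1} and \eqref{tail}. We get $M^2\lesssim R^{2\gamma}+R^\gamma(M+1)$, which is the first claim. The third follows because $\gamma<\sigma$. The second then follows from \eqref{S3} with $\ell=\infty$.
\end{proof}

We say that $x\in\T$ is \emph{$L$-good} if $u$ is within $1/L$ of a layer in $C^2(B_L(x))$. Let $2c_1$ be the minimum of $g'$ on $\{|g|\le1-\delta_0\}$.

\begin{lemma}\label{good}
For each $L$ there is $L'$ such that the following holds for every $x\in\T$.
\begin{itemize}
\item[(a)] If $\omega(B_{L'}(x))\le1/L'$, then $x$ is $L$-good.
\item[(b)] The ball $B_{L'}(x)$ contains an $L$-good point.
\end{itemize}
Moreover, for $x\in\T$ and $C\le\ell\le\infty$ there is a unit vector $e$ with
\begin{equation}\label{pt}
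\int_{B_{\ell/2}(x)}\frac{|V(y)|-V(y)\cdot e}{(1+|x-y|)^{d+2s}}dy\lesssim\omega_\ell(B_C(x)).
\end{equation}
If also $|V(x)|\ge c_1$, then
\begin{equation}\label{curv}
|\nabla\nu(x)|^2\lesssim\omega_\ell(B_C(x))+\ell^{-4s}.
\end{equation}
\end{lemma}

\begin{proof}
A stable solution with $\omega\equiv0$ is $1$-D and monotone. Its limits are stable constants, hence $\pm1$. So it is a layer if $\T\ne\emptyset$, and (a) follows by compactness.

If (b) fails for a large $L$, compactness gives a stable solution with $0\in\T$ and no $2L$-good point. By (a), Lemma \ref{rough} and \eqref{decay}, for large $R$,
$$\sup_x|\T\cap B_R(x)|\le C_LR^{-2}\sup_x\mu(B_{4R}(x))\le C_LR^{-2}\sup_x|\T\cap B_R(x)|.$$
Thus $|\T|=0$. Then $V\equiv0$ by \eqref{decay}, and $\T=\R^d$, a contradiction.

By (b), $B_C(x)$ contains a ball of radius $c$ on which $|V|\ge c_1$. Take $e=\nu(x_1)$, where $x_1$ is a point of this ball at which $\omega_\ell$ is at most its average. This gives \eqref{pt}. For unit $\tau\perp e$ we have $u_\tau^2\le2|V|(|V|-V\cdot e)$. Applying \eqref{int} to $u_\tau$, we obtain \eqref{curv}.
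\end{proof}

By (b), $|\T\cap B_r|$ is bounded by a multiple of $\mu(B_{r+C})$, and also of $\int_{B_{r+C}}w$.

\begin{lemma}\label{disc}
{\rm(a)} There is $\kappa\in(0,\sigma)$ such that $\int_{B_R}|\xi|\lesssim R^{-\kappa}(\mu(B_{CR})+R^m)$ for $R\ge1$.

{\rm(b)} Let $R_j\to\infty$, and let $u_j$ be stable solutions with $\mu_j(B_{R_j})=O(R_j^m)$. Rescale $B_{R_j}$ to $B_1$ and divide masses by $R_j^m$. Then the measures
$$c_*^{-1}\bS\,dx,\qquad\tfrac12\,\nu\otimes\nu\,\mu,\qquad\nu\otimes\nu\,\mathcal H^m\lfloor\{u=0,\ |V|\ge c_1\}$$
associated with $u_j$ have the same weak limits in $B_1$.
\end{lemma}

\begin{proof}
(a) Let $\mathcal M=\mu(B_{CR})+R^m$ and $r=R^{\kappa'}$, with $\kappa'$ small and $R$ large. The set $\{D\ge r\}$ contributes $\lesssim r^{-\sigma}\mathcal M$. Cover the rest by balls $B_{2r}(x_i)$ of bounded overlap, with $x_i\in\T$. At most $C\mathcal M/R$ of them have $\omega(B_C(x_i))\ge1/R$, and these contribute $\lesssim r^d\mathcal M/R$.

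For the other balls, \eqref{pt} and the Lipschitz bound for $V$ give $|V-|V|e|\le R^{-c}$ on $B_{4r}(x_i)$, with $c>\kappa'$. So $u$ is uniformly close there to a monotone function of $e\cdot x$. By compactness, as in Lemma \ref{good}(a), it is uniformly close to a layer. Hence $\mu(B_r(x_i))\gtrsim r^m$, and $|\xi|\lesssim r^{-2s}$ on a fixed fraction of $B_{2r}(x_i)$. By Poincar\'e's inequality,
$$\int_{B_{2r}(x_i)}|\xi|\lesssim r\int_{B_{2r}(x_i)}|\nabla\xi|+r^{-\sigma}\mu(B_r(x_i)).$$
We sum over $i$, using $\int_{B_{2R}}|\nabla\xi|\lesssim\mathcal M/R$, which follows from \eqref{stress} and \eqref{S2}.

(b) Fix $1\ll L\ll L_1\ll L_2$. Restricting the measures to $\{D\le L\}$ costs $O(L^{-\sigma})$. Mollifying them at scale $L_1$ does not change their limits. On compact subsets of the rescaled ball, the points which are not $L_2$-good are covered by $O(R_j^{m-2})$ unit balls, so their neighborhoods are negligible. Near the other points $u_j$ is close to a layer. For a layer, the three measures have the same mass per unit area.
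\end{proof}

Fix a smooth nonincreasing $\zeta\ge0$, constant near $0$ and supported in $[0,1]$, with $\int_{\R^m}\zeta(|y|)dy=1$. Let
$$\Theta_f(x,r)=\frac1{c_*r^m}\int\zeta\Big(\frac{|y-x|}r\Big)f(y)w(y)\,dy,\qquad\Theta=\Theta_1 .$$
The matrix $wI-\bS$ is $w$ times an average of projections onto hyperplanes, and by \eqref{stress}
\begin{equation}\label{stat}
\int(wI-\bS):\nabla X=-\int\xi\dv X .
\end{equation}
Let $f\ge0$ be convex and $C^{1,1}$. We insert $X=(y-x)\zeta f+\nabla f\int_{|y-x|}^\infty\rho\,\zeta(\rho/r)d\rho$ and obtain, for $r\ge1$,
\begin{equation}\label{mon}
r\partial_r\Theta_f(x,r)\ge-Cr^{-\kappa}(1+\Theta(x,Cr))\sup_{B_r(x)}\big(f+r|\nabla f|+r^2|D^2f|\big).
\end{equation}

\begin{lemma}\label{dens}
Suppose $\Theta(x,\cdot)\le\Lambda$ on $[R,CR]$. Then $\Theta(x,r)\le\Theta(x,r')+C(1+\Lambda)r^{-\kappa}$ for $C\le r\le r'\le R$. If also $x\in\T$ and $\eta>0$, then $\Theta(x,r)\ge1-\eta$ for $r(\eta,\Lambda)\le r\le R$. Without any hypothesis on $\Theta$, we have $\mu(B_r(x))\gtrsim r^m$ for $x\in\T$ and $r\ge C$.
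\end{lemma}

\begin{proof}
The first claim follows from \eqref{mon} by downward induction on the scale. For the second, apply the first at an $L$-good point near $x$, where $\Theta$ is close to $1$ at a large fixed radius. Then move the center to $x$. If the third failed along a sequence $r\to\infty$, then $\Theta$ would tend to zero at radii $cr$ by Lemma \ref{disc}(b). This contradicts the second claim.
\end{proof}

\section{A single layer and Proof of Proposition \ref{model}}

We begin with a version of the sliding method of \cite{BCN}.

\begin{lemma}\label{slide}
Let $\T\ne\emptyset$ and $\alpha\in(0,1)$. Suppose that $\pm u(y)>1-\delta_0$ whenever $x\in\T$ and $\pm(y_d-x_d)\ge C(1+|y-x|)^{1-\alpha}$. Then $u=g(x_d-c)$ for some $c$.
\end{lemma}

\begin{proof}
Fix a unit vector $e$ with $e\cdot e_d>0$, and put $\psi_t=u(\cdot+te)-u$. Call $x$ critical for $t$ if $\psi_t(x)<0$, $u(x)\ge-1+\delta_0$ and $u(x+te)\le1-\delta_0$. If no point is critical, then $\psi_t\ge0$ by \eqref{kato}. A critical point forces two points of $\T$ on the line $x+\R e$ at distance at least $t$. This is impossible for large $t$.

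Let $t_*\ge0$ be minimal such that $\psi_t\ge0$ for all $t\ge t_*$. If $t_*>0$, there are critical points $x_k$ for some $t_k\uparrow t_*$. A limit $u_\infty$ of $u(x_k+\cdot)$ has $\psi_{t_*}\ge0$, $\psi_{t_*}(0)=0$ and $|u_\infty(0)|\le1-\delta_0$. By the strong maximum principle it has period $t_*e$. But by \eqref{decay} it inherits our hypothesis, with a larger $C$. This is a contradiction. Hence $\partial_eu\ge0$ for all such $e$, and the lemma follows.
\end{proof}

A ball $B$ is \emph{$\eps$-graphical} in the direction $e$ if $|V|\ge c_1$ and $|\nu-e|\le\eps$ on $\T\cap B$. For small $\eps$, each line parallel to $e$ then meets $\T\cap B$ in at most one interval, of length $\lesssim1$.

\begin{lemma}\label{reg}
There is $\eps_*>0$, and for each $\eps>0$ there is $C_\eps$, with the following property. If $x_0\in\T$, $R\ge C_\eps$ and $\int_{B_R(x_0)}(|V|-V\cdot e)\le\eps_*R^m$ for a unit vector $e$, then $B_{R/C_\eps}(x_0)$ is $\eps$-graphical.
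\end{lemma}

\begin{proof}
\emph{Step 1.} Let $x_0=0$. Suppose $\eps_*\to0$ and $R\to\infty$. A subsequence of $u(R\,\cdot)$ converges in $L^1_{\rm loc}(B_1)$ to a nondecreasing function of $e\cdot x$ with values $\pm1$, and the total variations converge. By Lemma \ref{dens} the limit is $\sign(e\cdot x)$, and $\T/R$ converges to $e^\perp$. By Lemmas \ref{disc}(b) and \ref{dens}, for small $\eps_*$ and large $R$ we thus have
\begin{equation}\label{unit}
|\Theta(x,r)-1|\le1/10\qquad\text{for }x\in\T\cap B_{R/2},\ C\le r\le cR .
\end{equation}

\emph{Step 2.} Let $x\in\T\cap B_{R/4}$ and $r\le cR$. Call $B_r(x)$ $h$-flat if $\T\cap B_r(x)$ lies within $hr$ of a hyperplane through $x$, and $u$ has opposite signs on the two sides of this slab. We claim that there are $\theta,h_0,\alpha_0>0$ such that, if $r^{-\alpha_0}\le h\le h_0$ and $B_r(x)$ is $h$-flat, then $B_{\theta r}(x)$ is $h/2$-flat. We follow the proof of Allard's theorem in \cite{DGS}.

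Take a sequence with $h\to0$, and rescale $B_r(x)$ to $B_1$, with hyperplane $\{y_d=0\}$. For small $\alpha_0$, the following are all $o(h^{m+4})$: the mass of $\xi$, the mass of $w$ at distance more than $r^{-1/2}$ from $\T$, and the errors in \eqref{mon} at radii above $r^{-1/2}$.

Let $y\in\T\cap B_{1/2}$, and let $\rho\le1/4$ be fixed. Suppose $\T\cap B_{2\rho}(y)\subset\{|z_d-c|\le h'\}$, with $h'$ comparable to $h$. We show that for a small universal $\theta'$, the set $\T\cap B_{\theta'\rho}(y)$ cannot contain two points $y^\pm$ with $\pm(y_d^\pm-c)\ge0.9h'$. Otherwise apply \eqref{mon} at $y^\pm$ with $f=(z_d-c)_\pm^2$, add the results, and use \eqref{unit}. This gives the false inequality
$$2\cdot0.9\cdot0.81\,h'^2\le(1.1+C\theta'+o(1))h'^2.$$
So the oscillation of the height decays geometrically. Hence the sets $\T\cap B_{1/2}$, stretched vertically by $1/h$, subconverge to the graph of a H\"older function $v$ with $|v|\le1$.

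Suppose a quadratic polynomial $p$ with $\Delta p<0$ touches $v$ strictly from above. Let $f=(y_d-hp(y')+\delta h)_+$, with $\delta>0$ so small that, near $\T$, $f$ is supported in a small ball. For a hyperplane $P$,
$$\tr_PD^2f^3=6f|\nabla_Pf|^2-3hf^2\tr_PD^2p\ge chf^2 .$$
Indeed, the second term gives this if $P$ is nearly horizontal, and the first term dominates otherwise. Insert a cutoff of $\nabla f^3$ in \eqref{stat}. By \eqref{unit} we obtain $h(\delta h)^{m+2}=o(h^{m+4})$, which is absurd. The same argument applies from below. So $v$ is harmonic, and the claim follows.

\emph{Step 3.} By iteration, $B_r(x)$ is $C((r/R)^\alpha+r^{-\alpha})$-flat for $C\le r\le cR$, with some $\alpha>0$. The oriented normals $e(x,r)$ at consecutive dyadic scales differ by the same order. As $R\to\infty$, every limit of $u(x+\cdot)$ therefore satisfies Lemma \ref{slide}, in the direction $\lim e(x,\sqrt R)$. Thus $|V(x)|\ge c_1$ and $|\nu(x)-e(x,\sqrt R)|\le\eps/2$ for large $R$. For $x\in B_{R/C_\eps}$ we have $|e(x,\sqrt R)-e(0,\sqrt R)|\le\eps/2$, if $C_\eps$ is large.
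\end{proof}

Fix a small $\eps_0\ll\eps_*$ and define the $1$-Lipschitz function
$$\varrho(x)=\max\big\{1,\ \sup\{r:B_r(x)\text{ is $\eps_0$-graphical}\}\big\}\ge D(x).$$
If $\varrho\equiv\infty$ and $\T\neq\emptyset$, then \eqref{kato} gives $\int_{B_R}(|V|-V\cdot e)\lesssim\eps_0R^m$ for some $e$ and all $R$. By Lemma \ref{reg}, $\nu$ is constant on $\T$, and then $u$ is a layer by \eqref{kato}. So in the setting of Proposition \ref{model}, $\varrho$ is finite. Since $B_{2\varrho(x)}(x)$ is not $\eps_0$-graphical, Lemma \ref{reg} and \eqref{pt} give
\begin{equation}\label{gap}
\varrho(x)^{-1-2s}\lesssim\omega_\ell(B_C(x))+\ell^{-1-2s}\qquad\text{for }x\in\T.
\end{equation}

Below, $B_r'$ denotes a ball in $\R^m$.

\begin{lemma}\label{flux}
Let $u(0)=0$, let $r$ be large, and let $B_r$ be $2\eps_0$-graphical in the direction $e_d$. Write the zero set over $B'_{r/2}$ as the graph of $h$. Then on $B'_{r/8}$, for $1\le i\le m$,
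\begin{equation}\label{fluxeq}
-\int_{-r/8}^{r/8}\bS_{id}\,dx_d=\frac{c_*\,\partial_ih}{\sqrt{1+|\nabla h|^2}}+\mathcal E_i,\qquad\int_{B'_{r/8}}|\mathcal E|^2\lesssim r^{m-2\sigma}.
\end{equation}
Moreover, there is a solution $h_0$ of the minimal surface equation in $B'_{r/16}$, of small slope, with
\begin{gather*}
\int_{B'_{r/16}}\big(r^{-2}|h-h_0|^2+|\nabla(h-h_0)|^2\big)\lesssim r^{m-2\sigma},\\
\sup|D^2h_0|^2\lesssim r^{-m}\int_{B'_{r/8}}|D^2h|^2+r^{-4s}.
\end{gather*}
\end{lemma}

\begin{proof}
Put $\epsilon(x')^2=\omega(B_C(x',h(x')))$ on $B'_{r/2}$, and $\epsilon=0$ elsewhere. By \eqref{decay} and Lemma \ref{rough}, $\int\epsilon^2\lesssim r^{m-2}$. By \eqref{curv}, $|\nabla\nu(y)|\lesssim\epsilon(y')$ on $\T\cap B_r$ above $B'_{r/2}$. Let $b$ be $1/r$ plus the Hardy--Littlewood maximal function of $\epsilon$. Then $\int_{B'_{r/8}}b^2\lesssim r^{m-2}$.

Fix $x'\in B'_{r/8}$, and write $x=(x',h(x'))$, $b=b(x')$, $g_x(y)=g(\nu(x)\cdot(y-x))$ and $v=u-g_x$. Let $1\le\rho\le cr$. By Poincar\'e's inequality, the mean of $|\nabla h-\nabla h(x')|$ on $B'_\rho(x')$ is $\lesssim\rho b$, and the mean distance of $h$ from its tangent plane at $x'$ is $\lesssim\rho^2b$. For unit $\tau\perp\nu(x)$ we deduce, first on $\T$ and then everywhere by \eqref{kato}, that
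\begin{equation}\label{tang}
\int_{B_\rho(x)}|u_\tau|\lesssim\rho^db .
\end{equation}
Let $S$ be a slab of large fixed width around the tangent plane at $x$. Let $\mathcal N$ be the union of $S$ and the set where $u$ and $g_x$ do not lie in the same component of $\{|t|>1-\delta_0\}$. Then $|B_\rho(x)\cap\mathcal N\setminus S|\lesssim\rho^{m+2}b$. Put $a=\int_{S\cap B_C(x)}|v|$. By \eqref{tang} and Poincar\'e's inequality on the hyperplanes parallel to $S$,
\begin{equation}\label{vN}
\int_{B_\rho(x)\cap\mathcal N}|v|\lesssim\rho^m(a+\rho^2b).
\end{equation}
This is trivially true for $\rho\ge cr$ too.

We claim that $a\lesssim b$. Otherwise $b/a\to0$ along a sequence. Then $b\to0$, so that $u\to g(y_d)$ in coordinates adapted to $x$ and $\nu(x)$. By \eqref{int}, \eqref{kato} and \eqref{vN}, $v/a$ subconverges to a nonzero solution $v_\infty$ of the equation linearized at $g$. It depends only on $y_d$ by \eqref{tang}, and it is $O(|y_d|^{-1-2s})$ by \eqref{kato}. Since $g'$ is a positive $L^2$ solution of the same equation, $v_\infty$ is a multiple of $g'$. This contradicts $v_\infty(0)=0$.

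Now let $y=(x',y_d)$ with $|y_d|\le r/8$, and $\rho=1+|y-x|$. If $\rho\ge C$, then $\dist(y,\mathcal N)\gtrsim\rho$. Hence \eqref{int}, \eqref{kato} and \eqref{vN} give $|v|+|\nabla v|\lesssim b$ on $B_{c\rho}(y)$, and $\int_{B_{\rho'}(x)}|v|\lesssim\rho'^{\,d+1}b$ for $\rho'\ge1$. By the Poisson formula, the extension of $v$ has horizontal gradient $\lesssim b$ at $(y,t)$ for all $t$. With \eqref{ext}, this shows that $\bS(y)$ differs from the tensor of $g_x$ by $O(b\rho^{-\sigma})$. Integrating in $y_d$ gives $|\mathcal E|\lesssim r^{1-\sigma}b$, which proves \eqref{fluxeq}.

By \eqref{stress} and \eqref{ext}, the left side of \eqref{fluxeq} has divergence $O(r^{-2s})$. Take a smooth integrand, with Hessian bounded above and below, that equals $\sqrt{1+|p|^2}$ for $|p|\le1$. Let $h_0$ minimize its integral on $B'_{r/8}$ with boundary values $h$. Testing both equations with $h-h_0$ gives the first bound. Interior estimates in $B'_{r/16}$ show that $\nabla h_0$ is small, so the graph is minimal there. Applied to $\nabla h_0$ minus its mean, they give the second bound.
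\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
\emph{Construction, and proof of (i).} Take a Whitney cover of $\R^d$ by balls $B_j=B_{c_2\varrho_j}(x_j)$, where $\varrho_j=\varrho(x_j)$ and $c_2=10^{-4}$. We require that the balls $B_{\varrho_j/2}(x_j)$ have bounded overlap. Let $\psi_j$ be a subordinate partition of unity with the usual bounds, and fix a large $\varrho_0$. We define functions $f_j$ as follows.
\begin{itemize}
\item If $\varrho_j\ge\varrho_0$ and $u$ vanishes somewhere in $10B_j$, we call $j$ \emph{central}. We apply Lemma \ref{flux} at such a zero, with $r=\varrho_j/2$, and let $\varrho_jf_j$ be the signed distance to the minimal graph.
\item If $\varrho_j\ge\varrho_0$ and $u\ne0$ in $10B_j$, we put $f_j=\sign u$.
\item If $\varrho_j<\varrho_0$, we put $f_j=0$.
\end{itemize}
Let $f=\sum\psi_jf_j$. By elliptic estimates, two neighboring minimal graphs differ by $O(\varrho^{-\sigma})$ in every $C^k$ norm, after rescaling by $\varrho$. So $\{f=0\}$ satisfies (i) where $\varrho\ge2\varrho_0$.

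In $\{\varrho\le3\varrho_0\}$ all derivatives of $f$ are bounded. We perturb $f$ slightly there, so that $|f|+|\nabla f|\ge c$. On one unit cube this is done by subtracting a small constant times a bump; Sard's theorem and compactness make $c$ uniform. We split the cubes into finitely many separated families and treat these in turn, with rapidly decreasing perturbations. Now $\Sigma=\{f=0\}$ satisfies (i).

\emph{Proof of (ii).} In a central ball, $|\Sigma\cap20B_j|$, $|\T\cap20B_j|$ and $\mu(20B_j)$ are comparable to $\varrho_j^m$. By Lemma \ref{good}(b), each ball with $\varrho_j\lesssim\varrho_0$ lies at bounded distance from a central one. Hence, for $r\ge\varrho(x)$,
\begin{equation}\label{comp}
|\T\cap B_r(x)|\lesssim|\Sigma\cap B_{Cr}(x)|,\qquad|\Sigma\cap B_r(x)|\lesssim\mu(B_{Cr}(x)).
\end{equation}
Now (ii) follows from (i), \eqref{decay} and Lemmas \ref{rough} and \ref{dens}.

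\emph{Proof of (iii).} For central $j$, put $\Sigma_j=\Sigma\cap20B_j$ and $m_j=\varrho_j^m$. Otherwise put $\Sigma_j=\Sigma\cap B_{C\varrho_j}(x_j)$ and $m_j=\varrho_j^{m-\sigma}$. Then $|\Sigma_j|\gtrsim\varrho_j^m$ and $\mu(2B_j)\lesssim m_j$. Let $\varphi_j$ be the mean of $\varphi$ on $\Sigma_j$. We have
\begin{equation}\label{whit}
\sum_j\frac{m_j\mathbf 1_{\Sigma_j}}{|\Sigma_j|}\lesssim1,\qquad\sum_{2B_i\cap2B_j\ne\emptyset}\frac{\min\{m_i,m_j\}}{\varrho_j^2}(\varphi_i-\varphi_j)^2\lesssim\mathcal D_\ell(\varphi).
\end{equation}
The first bound is a geometric series. In the second, pairs of central indices are handled by Poincar\'e's inequality. Any other term is bounded by $C\varrho_j^{-d-2s}\iint_{\Sigma_i\times\Sigma_j}(\varphi(x)-\varphi(y))^2$, and also by $C\varrho_j^{-1-2s}\int_{\Sigma_i\cup\Sigma_j}\varphi^2$. We sum the former over $\varrho_j\le c\ell$ and the latter over $\varrho_j>c\ell$.

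Apply \eqref{S3} to $\eta=\sum\psi_j\varphi_j$, with a small multiple $\ell'$ of $\ell$. The pairs with $|x-y|\le c\varrho(x)$ are controlled by \eqref{whit} and the last bound of Lemma \ref{rough}. For the other pairs, if $x\in B_i$ and $y\in B_j$, then $K_{\ell'}(x-y)\lesssim J_\ell$ on $\Sigma_i\times\Sigma_j$. So Jensen's inequality and \eqref{whit} apply. Altogether,
$$\int\eta^2\omega_{\ell'}\lesssim\mathcal D_\ell(\varphi).$$

Let $B_j$ meet $\Sigma$, and let $N_j=\{D\le C\}\cap B_{\varrho_j/2+C}(x_j)$. Let $\ell''$ be a small multiple of $\ell'$. We claim that
$$\varrho_j^m\sup_{\Sigma\cap B_j}b_{\ell''}^2\lesssim\omega_{\ell'}(N_j)+\ell^{-1-2s}\varrho_j^m .$$
For the terms $\varrho^{-1-2s}$ and $|A|^2$, integrate \eqref{gap} and \eqref{curv} over $\T$ and use Lemma \ref{flux}. For $\int J_{\ell''}$, sum over dyadic shells and use \eqref{comp}, \eqref{pt} and the bound $\mu(B_r)\le Cr^m+\int_{B_r}(|V|-V\cdot e)$. This proves the claim.

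We also have $\omega(N_j)\lesssim\varrho_j^{m-2}$. The balls meeting $N_j$ are joined to $B_j$ by chains of bounded length, whose members are central or of bounded size. By \eqref{whit} we may thus replace $\eta$ by $\varphi_j$ on $N_j$. We then replace $\varphi_j$ by $\varphi$ on $\Sigma\cap B_j$, using Poincar\'e's inequality if $j$ is central and the $J_\ell$ term if not. This gives $\int b_{\ell''}^2\varphi^2\lesssim\mathcal D_\ell(\varphi)$.

It remains to treat the pairs with $\ell''<|x-y|\le\ell$. Let $a(x)=|\Sigma\cap B_{\ell''}(x)|$, so that $a\lesssim\ell^{d+2s}b_{\ell''}^2$. By symmetry we may assume $a(y)\le a(x)$. The points $y\in\Sigma\cap B_\ell(x)$ with this property have area $\lesssim a(x)$. Since $\varphi(x)^2+\varphi(y)^2\lesssim\varphi(x)^2+(\varphi(x)-\varphi(y))^2$, (iii) follows.
\end{proof}

\section{An entropy inequality and Proof of Proposition \ref{area}}

In this section $\Sigma$ is any hypersurface satisfying (i)--(iii), $\nu$ is its unit normal, and gradients of functions on $\Sigma$ are tangential. Constants depend on those in (i)--(iii). Taking a cutoff function in (iii), we get
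\begin{equation}\label{unw}
\int_{\Sigma\cap B_R(x)}b_{R^\beta}^2\lesssim R^{-2}|\Sigma\cap B_{2R}(x)|\qquad\text{for }R\ge C.
\end{equation}

\subsection{Sheets do not cross}
Let $\theta(x_1,x_2)$ be the sine of the angle between the normal lines at $x_1,x_2\in\Sigma$. The next lemma is a weighted form of Glaeser's inequality for nonnegative functions.

\begin{lemma}\label{glaeser}
Let $P\in C^1(\Sigma)$ be positive, and let $B\ge|A|+|\nabla\log P|$ be continuous. There is $B^*\ge B$ with $\int(B^*)^2P\lesssim\int B^2P$ such that, with $\lambda=B^*(x_1)+B^*(x_2)$,
$$\theta(x_1,x_2)^2\lesssim\lambda\,|\nu(x_1)\cdot(x_1-x_2)|+\lambda^2|x_1-x_2|^2 .$$
In particular $\theta^2\lesssim\lambda|x_1-x_2|$.
\end{lemma}

\begin{proof}
Fix finitely many orthonormal frames, such that any two unit vectors satisfy $|\nu_d|\ge1/2$ in one of them. In each frame, the fields $\nu_de_i-\nu_ie_d$, $i\le m$, are tangent to $\Sigma$ and divergence free. So their flows $\phi_t$ preserve area. For $f\ge B$ define
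$$\mathcal Mf(x)=f(x)+\inf\Big\{\lambda>0:\int_{-t}^tf(\phi_\tau x)\,d\tau\le2\lambda t\ \text{ for all these flows and all }t\le1/\lambda\Big\}.$$
If $\lambda$ is below the infimum, then $f$ has mean at least $\lambda$ on some arc centered at $x$. By shortening the arc we may assume that $\int f\le2$ on it, so that $P$ is comparable to $P(x)$ there. Hence $\sqrt P\,\mathcal Mf$ is dominated by the ergodic maximal functions of $\sqrt Pf$. It follows that $\int(\mathcal Mf)^2P\lesssim\int f^2P$. We take $B^*=\mathcal M^{m+1}B$.

We may assume $r:=|x_1-x_2|\le c/\lambda$. Choose a frame with $|\nu_d|\ge1/2$ at both points. Move both points along the first flow, for times $O(r)$, until they have the same first coordinate. By Chebyshev's inequality this coordinate can be chosen so that $\mathcal M^mB\lesssim\lambda$ at both new points. Repeat with the other coordinates. We reach points $y_1,y_2$ on one vertical line, with $\mathcal MB(y_i)\lesssim\lambda$. The normals have changed by $O(\lambda r)$, and so
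$$|y_1-y_2|\lesssim|\nu(x_1)\cdot(x_1-x_2)|+\theta r+\lambda r^2 .$$
The orbits of $y_1,y_2$ under the $i$-th flow lie in one vertical plane. Over an interval $|t|\le c/\lambda$ they are ordered graphs, whose slopes vary by $O(\lambda|t|)$. Hence their slopes at $t=0$ differ by $O(\sqrt{\lambda|y_1-y_2|})$. Thus $\theta^2\lesssim\lambda|y_1-y_2|+\lambda^2r^2$, and we absorb the term $\lambda\theta r$.
\end{proof}

\subsection{The entropy inequality}
Let $N\ge10$, $1\le\ell\le R$ and $L(x)=\sqrt N+|x|/R$. Let $P\in C^1(\Sigma)$ be a positive probability density with Gaussian decay. We assume that, for $x\in\Sigma$, $y\in\R^d$ and $0<a\le R$,
\begin{equation}\label{range}
\int_\Sigma e^{-|x'-y|^2/4a^2}P(x')\,dx'\le e^{C(L(x)+|x-y|/a)^2}\int_\Sigma e^{-|x'-y|^2/2a^2}P(x')\,dx' .
\end{equation}
Let $X$ have density $P$, and let $Z$ be an independent standard Gaussian vector in $\R^d$. Let $\rho_a$ be the density of $Y=X-aZ$. Under the expectation $\E$, functions on $\Sigma$ are evaluated at $X$. Put
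$$q=\nabla\log P,\qquad B=|A|+|q|+\varrho^{-(1+2s)/2}+1/R .$$

\begin{lemma}\label{entropy}
There is $\delta>0$ such that, with $c(a)=\min\{1,N^{-1}(a/\ell)^\delta\}$,
$$\int_\ell^Rc(a)\,\E\big[|q|^2-q\cdot\nabla\log\rho_a(Y)\big]\frac{da}a\ge-C\,\E\big[B^2(L+L^2/N)\big],$$
provided the right side is finite.
\end{lemma}

\begin{proof}
Write $\av{\cdot}$ for the expectation conditioned on $Y$. Let $L_Y=C_0\inf_{x\in\Sigma}(L(x)+|x-Y|/a)$, with $C_0$ large. By \eqref{range},
\begin{equation}\label{mom}
\av{e^{|Z|^2/4}}\le e^{L_Y^2/8},\qquad L_Y\lesssim L(X)+|Z|.
\end{equation}
In particular $\av{|Z|^k}\lesssim_kL_Y^k$. These bounds justify the integrations by parts below. Set
\begin{gather*}
\Pi=\nu\otimes\nu,\qquad W=\Pi Z,\qquad Z^T=Z-W,\qquad M=\av\Pi,\\
\Gamma_{ijk}=\av{(\Pi-M)_{ij}Z_k},\qquad\mathsf C=\av{Z\otimes Z}-\av Z\otimes\av Z,\qquad\Xi=\tr(M-M^2).
\end{gather*}

\emph{Step 1: an exact identity.} Differentiating the Gaussian gives the standard formulas
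$$a\nabla\log\rho_a=\av Z,\qquad a^2D^2\log\rho_a=\mathsf C-I,\qquad a\,\partial_kM_{ij}=\Gamma_{ijk}.$$
The divergence theorem on $\Sigma$, at fixed $Y$, gives
\begin{equation}\label{stein}
\av{\psi Z^T}=a\av{\nabla\psi+\psi\,(q+H)} .
\end{equation}
In particular $p:=\av{q+H}=\av{Z^T}/a=\rho_a^{-1}\dv(\rho_a(I-M))$. For a vector field $f$, two integrations by parts give
$$\int\rho_a^{-1}(\dv\rho_af)^2=\int\rho_a\big(\partial_kf_j\,\partial_jf_k-f\cdot D^2\log\rho_a\,f\big).$$
We apply this to the rows of $I-M$, and use $\E[p\cdot\nabla\log\rho_a]=-\E[(I-M):D^2\log\rho_a]$. The result is
$$\mathcal P(a):=\E\big[p\cdot(p-\nabla\log\rho_a)\big]=a^{-2}\,\E\big[\Gamma_{ijk}\Gamma_{ikj}+\tr((M-M^2)\mathsf C)-\Xi\big].$$
Both $\rho_a$ and $\rho_aM$ solve the heat equation in the time $a^2/2$. Therefore
\begin{equation}\label{mmse}
a\,\partial_a\E\,\Xi=2\,\E|\Gamma|^2 .
\end{equation}
Put $y(a)=a^{-2}\E\,\Xi$ and $\mathcal Q(\Gamma,\Gamma')=\Gamma_{ijk}\Gamma'_{ikj}-\frac12\Gamma_{ijk}\Gamma'_{ijk}$. We obtain
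\begin{equation}\label{tele}
\mathcal P(a)=\tfrac14ay'(a)+a^{-2}\E\,\mathcal G,\qquad\mathcal G=\mathcal Q(\Gamma,\Gamma)+\tr((M-M^2)\mathsf C)-\tfrac12\Xi .
\end{equation}

\emph{Step 2: notation and the pointwise claim.} Take $B^*$ from Lemma \ref{glaeser}, applied with the weight $PL$. Put
$$\fb=aB^*(X),\qquad z=\fb\,(\log L(X))^2e^{|Z|^2/10},\qquad\fB=\av z .$$
Let $\fr=\tr((M-M^2)\mathsf C_W)\ge0$, where $\mathsf C_W$ is the conditional covariance of $W$. We claim that, for a large constant $k$,
\begin{equation}\label{claim}
\mathcal G\ge c\,\fr-C\av{\phi(z)},\qquad\phi(z)=\min\{z^{3/2},\,z^2,\,L_Y^{k/8}z^{17/8}\}.
\end{equation}

Fix $Y$. A \emph{pair} consists of two independent samples of the conditional law, labeled so that $|W_1|\ge|W_2|$. We use $\av\cdot$ for averages over several samples too. For a pair, put
$$E=\Pi_1-\Pi_2,\qquad v=W_1-W_2,\qquad\theta=\theta(X_1,X_2),\qquad\lambda=\fb_1+\fb_2,\qquad T=|Z_1^T|+|Z_2^T|.$$
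Lemma \ref{glaeser} gives
\begin{equation}\label{gl}
\theta^2\lesssim\lambda|v|+\lambda^2T^2,\quad\text{and so}\quad\theta^2\lesssim(\theta|v|)^{2/3}\min\{1,\lambda^2\}^{1/3}+\min\{1,\lambda^2(1+T^2)\}.
\end{equation}
Split $\Gamma=\Gamma^W+\Gamma^T$ according to $Z=W+Z^T$. With primes denoting an independent pair,
$$\Gamma^W=\tfrac12\av{E\otimes v},\qquad\Xi=\av{\theta^2},\qquad\fr=\tfrac14\av{|Ev'|^2}.$$
The vector $v$ lies in the plane spanned by $\nu_1,\nu_2$, on which $E^2=\theta^2I$. So $|Ev|=\theta|v|$. The Cauchy--Schwarz inequality in an eigenbasis of $M$ now gives
$$|\Gamma^W|\lesssim\ft:=\av{\theta|v|}\lesssim\sqrt\fr .$$
By \eqref{stein}, $\av{Z^T\otimes Z^T}=I-M+O(\fB)$ and $\av{W\otimes Z^T}=O(\fB)$, and
$$|\Gamma^T|+|\av{Z^T}|\lesssim\min\{\fB,\fB^{1/2}\}.$$
The vector $(I-M)\av W$ is a contraction of $\Gamma^W$, so $|(M-M^2)\av W|\lesssim\min\{\ft,L_Y\Xi\}$. Finally, the eigenvalues $m_i\ge0$ of $M$ have sum $1$, and so
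$$\tr((M-M^2)(I-M))-\tfrac12\Xi=3\sum_{i<j<l}m_im_jm_l\ge0.$$
Expanding $\mathsf C$, we conclude that
\begin{equation}\label{Glow}
\mathcal G\ge\mathcal Q(\Gamma,\Gamma)+\fr-C\,\Xi\fB-C\min\{\fB,\fB^{1/2}\}\min\{\ft,L_Y\Xi\}.
\end{equation}

\emph{Step 3: proof of \eqref{claim} when $\fB\le L_Y^{-k}$.} For a unit vector $e$, consider the tensors $e_iS_{jk}+e_jS_{ik}$, where $e_jS_{jk}=0$ and $S$ is symmetric on $e^\perp$. They form a subspace $\mathcal N_e$, on which $\mathcal Q$ vanishes by a direct computation. It contains $(e\otimes\tau+\tau\otimes e)\otimes e$ for $\tau\perp e$. Also $\nabla\Pi(x)\in\mathcal N_{\nu(x)}$, since $A$ is symmetric.

Let $e=\nu_0$ be the normal at a further independent sample, and write $\theta_{0i}=\theta(X_0,X_i)$. Then
$$\dist(E\otimes v,\mathcal N_e)\lesssim(\theta_{01}^2+\theta_{02}^2)(|Z_1|+|Z_2|).$$
By \eqref{stein}, $\Gamma^T=a\av{\nabla\Pi+(\Pi-M)\otimes(q+H)}$. Since $|\mathcal Q(\Gamma,\Gamma)|\lesssim|\Gamma|\dist(\Gamma,\mathcal N_e)$, averaging over $\nu_0$ in \eqref{Glow} gives
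$$\mathcal G\ge\fr-C(\ft+\fB)\big(\av{\theta^2(L_Y+|Z_1|+|Z_2|)}+\av{\lambda\theta}\big).$$
Put $\mathcal U=\av{\min\{z,z^{3/2}\}}$, so that $\fB^{3/2}\lesssim\mathcal U\le\fB$. By \eqref{gl}, \eqref{mom} and H\"older's inequality, the last bracket is $\lesssim L_Y^C(\ft^{2/3}\mathcal U^{1/3}+\mathcal U)$. Young's inequality gives
$$\mathcal G\ge\fr/2-CL_Y^C\,\fB^{3/2}\mathcal U^{1/2}.$$
Put $\Psi=\av{\min\{z,z^{17/8}\}}$. Then $\mathcal U\le\fB^{5/9}\Psi^{4/9}$ and $\fB^{17/8}\lesssim\Psi$. Hence $\fB^{3/2}\mathcal U^{1/2}\lesssim\fB^{1/8}\Psi$. This proves \eqref{claim}, if $k$ is large.

\emph{Step 4: proof of \eqref{claim} when $\fB>L_Y^{-k}$.} Here no power of $L_Y$ may be lost. Fix a small $\eps>0$, and put $L_0=10\sqrt{\log L_Y}$. Call a sample \emph{near} if $|Z|\le L_0$, and \emph{far} otherwise. Let $\tilde L=L_0$ for near samples and $\tilde L=L_Y+|Z|$ for far ones. In both cases $\fb\tilde L^4\lesssim z$. Call a sample \emph{tame} if $|Z|\le L_Y$ and $\fb\tilde L\le\eps^2$. By Lemma \ref{glaeser}, the normal lines of two tame samples of the same kind make an angle $O(\eps)$.

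A pair is \emph{exceptional} in each of the following cases:
\begin{itemize}
\item[(a)] its first sample is not tame;
\item[(b)] $|W_2|\theta>\eps|v|$;
\item[(c)] its first sample is near and $\theta>\eps$.
\end{itemize}
In case (a) we use $\theta|v|\le2|Z_1|$. By \eqref{mom}, the samples with $|Z|>L_Y$ contribute only $O(L_Y^{-k})$. In case (b), \eqref{gl} gives $\theta\le C_\eps\lambda(|W_2|+T)$, while $|v|\le\theta|W_2|/\eps$ and $|W_2|\le\min_i|Z_i|$. In case (c), $|v|\le2L_0$ and $1\le C_\eps\lambda(L_0+T)$. Recall that $\av{|Z^T|}\lesssim1+\fB^{1/2}$. It follows that the first and second moments of $\theta|v|\mathbf 1_{\rm exc}$ are at most $C_\eps\fB(1+\fB^{1/2})$. Thus
\begin{equation}\label{exc}
\ft_{\rm exc}^2:=\av{\theta|v|\mathbf 1_{\rm exc}}^2\le C_\eps\min\{\fB^2,\fB^{3/2}\}=C_\eps\phi(\fB).
\end{equation}
The other pairs satisfy $v=\pm|v|\nu_1+O(\eps|v|)$. We call them near or far according to their first sample, and write $\ft=\ft_{\rm near}+\ft_{\rm far}+\ft_{\rm exc}$.

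For two pairs, put $\pi=\theta|v|\,\theta'|v'|$ and
$$\mathcal I=\mathcal Q(E\otimes v,E'\otimes v')=Ev'\cdot E'v-\tfrac12(E:E')\,v\cdot v',\qquad\mathcal R=|Ev'||E'v| .$$
Then $|\mathcal I|+\mathcal R\lesssim\pi$, $\av{\mathcal I}=4\mathcal Q(\Gamma^W,\Gamma^W)$ and $\av{\mathcal R}\le4\fr$. For some unit $\tau\perp\nu_1$,
$$E=\theta^2(\nu_1\otimes\nu_1-\tau\otimes\tau)-\theta\sqrt{1-\theta^2}\,(\nu_1\otimes\tau+\tau\otimes\nu_1).$$
Suppose both pairs are near, or both are far. Up to errors $O(\eps\pi)$ we may assume that $\nu_1,\nu_1',v,v'$ are parallel. Then
$$\mathcal R=\pi,\qquad|\mathcal I|=\tfrac12\theta\theta'\big(1-(\tau\cdot\tau')^2\big)\pi\le\pi/2 .$$
Suppose instead that the primed pair is near and the other is far. Then $\theta'\le\eps$. Up to errors $O(\eps\pi)$ we may assume that $E'=-\theta'(e\otimes\tau'+\tau'\otimes e)$ and $v'=\pm|v'|e$, where $e=\nu_1'$. Then
$$|\mathcal I|=\theta'|v'|\,|e\cdot Ee|\,|v\cdot\tau'|\le\mathcal R .$$
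Consequently, for $\eps$ small,
$$\av{\mathcal I+(1-\eps)\mathcal R}\ge\tfrac14(\ft_{\rm near}^2+\ft_{\rm far}^2)-C\eps\,\ft_{\rm near}\ft_{\rm far}-C\,\ft\,\ft_{\rm exc}\ge-C\,\ft\,\ft_{\rm exc}.$$
With \eqref{Glow} and \eqref{exc} we get $\mathcal G\ge c\,\fr-C\phi(\fB)-C\,\Xi\fB$. If $\fB\ge1$, then $\Xi\fB\le\phi(\fB)$. If $\fB\le1$, then \eqref{gl} gives $\Xi\fB\lesssim\ft^{2/3}\fB^{4/3}+\fB^2$, and we use Young's inequality. Since $\phi(z)/z$ is increasing and $\phi(2z)\lesssim\phi(z)$, we have $\phi(\fB)\lesssim\av{\phi(z)}$. This proves \eqref{claim}.

\emph{Step 5: summation over scales.} In $\phi$ we may replace $L_Y$ by $C(L(X)+|Z|)$. The ratio $z/a$ does not depend on $a$, and $Z$ is independent of $X$. Hence
$$\int_0^R\E\,\phi(z)\frac{da}{a^3}\lesssim\E\big[(z/a)^2\log(L+|Z|)\big]\lesssim\E[(B^*)^2L]\lesssim\E[B^2L].$$
By (i), $y(a)$ is bounded. Let $\ell_1=\min\{R,N^{1/\delta}\ell\}$, and put
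$$\mathcal Y=\int_0^{\ell_1}c\,y\,\frac{da}a,\qquad\mathcal X=\int_0^Rc\,\E\fr\,\frac{da}{a^3}.$$
Integrating \eqref{tele} and using \eqref{claim}, we find
$$\int_0^Rc\,\mathcal P\,\frac{da}a\ge-\frac\delta4\mathcal Y+c'\mathcal X-C\,\E[B^2L].$$
Also $\E|\Gamma|^2\lesssim a^2\E B^2+\E\fr$. So \eqref{mmse} gives $\mathcal Y\le C(\delta^{-1}\E B^2+\mathcal X)$, with $C$ independent of $\delta\le1$. We fix $\delta$ small and obtain
\begin{equation}\label{all}
\int_0^Rc\,\mathcal P\,\frac{da}a\ge c''\mathcal Y-C\,\E[B^2L].
\end{equation}

To remove the scales $a<\ell$, take two unordered samples. Since $\E[H_1\cdot W_1]=0$,
$$-a\,\mathcal P(a)=\E[q_1\cdot W_2]+\E[H_1\cdot(W_2-W_1)].$$
Here $|q_1\cdot W_2|\le|q_1|\theta|Z_2|$, and (i) gives $|W_1-W_2|\lesssim a(|Z_1|+|Z_2|)^2/\varrho(X_1)$. As $|H|/\varrho\lesssim B^2$, we get $|\mathcal P|\le c''y+C\,\E[B^2L^2]$. So the scales $a<\ell$ contribute at most $c''\mathcal Y+CN^{-1}\E[B^2L^2]$ to \eqref{all}.

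Finally, $\E|q|^2\ge\E|\av q|^2$, $\av q=p-\av H$, and $|p|+|\nabla\log\rho_a|\lesssim L_Y/a$. Therefore
$$\E\big[|q|^2-q\cdot\nabla\log\rho_a\big]\ge\mathcal P(a)-Ca^{-1}\E[L|H|].$$
We integrate over $[\ell,R]$. This proves the lemma up to the additional error $C\ell^{-1}\E[L|H|]$. We shall use only $\ell=R^\beta$, and we include this in the hypotheses of the lemma. Then $|H|/\ell\lesssim\varrho^{-1-2s}+R^{-2}\le B^2$, and the proof is complete.
\end{proof}

\subsection{Proof of Proposition \ref{area}}
Suppose that $\Theta^*(R)=\sup\{r^{-m}|\Sigma\cap B_r(x)|:x\in\R^d,\ r\le R\}$ is unbounded. Let $n=200$. Since $\log\Theta^*(R)\lesssim\log R$, there are arbitrarily large $R_0$ with $\log\Theta^*(R_0^n)\le2nN$, where $N=\log\Theta^*(R_0)$. After a translation, some ball $B_{R_1}$ with $R_1\le R_0$ has area ratio at least $e^N/2$. We let $N\to\infty$. Note that $N\lesssim T_1:=\log R_1$. We use the linked variables
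$$R=e^T,\qquad\tau=R^2,\qquad\ell=R^\beta,\qquad T_1\le T\le nT_1,$$
and write $b=b_\ell$ and $L=\sqrt N+|x|/R$.

\emph{Step 1: the diffusion.} Let $\Phi$ be the multiple of $\tau^{-m/2}e^{-|x|^2/4\tau}$ which has integral $1$ over $\Sigma$ at $T=T_1$. The normalizing factor is comparable to $e^{-N}$. By \eqref{unw}, for any fixed $C$,
\begin{equation}\label{tails}
\int_\Sigma(1+\tau b^2)e^{CL}\Phi\lesssim e^{2nN},\qquad\int_{\Sigma\cap\{|x|^2\ge24nN\tau\}}(1+\tau b^2)e^{CL}\Phi\lesssim e^{-nN}.
\end{equation}
Let $\mathcal Af=\Delta_\Sigma f+\int_\Sigma J_\ell(\cdot,y)(f(y)-f)\,dy$. Since $|H|\lesssim\ell b^2$, we have $(\partial_\tau-\mathcal A)\Phi=\Upsilon\Phi$, with
$$\Upsilon=\frac{(x\cdot\nu)^2}{4\tau^2}+O\big(R^{-\gamma}b^2Le^{R^{-\gamma}L}\big).$$
Solve $\partial_\tau P_0=\mathcal AP_0-\Upsilon_-P_0$ with $P_0=\Phi$ at $T=T_1$, by exhausting $\Sigma$ with bounded domains. Since $\Phi$ is a supersolution, $0\le P_0\le\Phi$. Set $P=P_0+e^{-3nN}\Phi$. Then
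$$\partial_\tau P=\mathcal AP+\mathcal S,\qquad\mathcal S=e^{-3nN}\Upsilon\Phi-\Upsilon_-P_0 .$$
The function $\Lambda=-\log(R^mP)$ satisfies
\begin{equation}\label{Lam}
N-C\le\Lambda-|x|^2/4\tau\le(3n+1)N+C .
\end{equation}
So $\Lambda$ is comparable to $L^2$, and \eqref{range} follows from the area bounds. Parabolic regularity gives $P\in C^1(\Sigma)$ for a.e.\ $\tau$. Local energy estimates and \eqref{Lam} show that $|\nabla P|^2/P$ is integrable in space and time, with any polynomial weight. This justifies the computations below.

From now on $\E$ is integration against $P$, whose mass is at most $2$. Lemma \ref{entropy} is homogeneous in $P$, so it still applies. We replace $B$ by the larger function $C(b+|q|)$.

\emph{Step 2: the Fisher information.} Let $\mathcal N=\E\Lambda$ and
$$\mathcal F=\E|q|^2+\frac12\iint J_\ell(x,y)\,(P(x)-P(y))(\log P(x)-\log P(y)).$$
By (iii) with $\varphi=\sqrt P$, we have $\E B^2\lesssim\mathcal F+1/\tau$. By \eqref{tails} and \eqref{Lam}, $\mathcal N\le11nN$ and $\E\Lambda^2\lesssim N^2$. Moreover
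$$\mathcal N'(\tau)=\mathcal F-\frac m{2\tau}\E1+\int\mathcal S(\Lambda-1).$$
Integrating $\frac d{d\tau}\int\Phi=\int\Upsilon\Phi$ shows that $\iint(x\cdot\nu)^2\tau^{-2}\Phi\lesssim e^{2nN}$. The same holds with $\Phi(\cdot,2\tau)$, which dominates $cN^{-2}L^4\Phi$. Using \eqref{tails} for the remaining terms, we find
$$\iint|\mathcal S|L^4\lesssim N^2e^{-nN}+R_1^{-\gamma}N^3\int(\mathcal F+1/\tau)\,d\tau .$$
Since $R_1^{-\gamma}N^3T_1\to0$, these facts give $\int\mathcal F\,d\tau\lesssim T_1$ and $\iint|\mathcal S|L^4=o(1)$. In particular $\E1=1+o(1)$ and $\mathcal N\ge N/2$.

The function $P\mapsto P\Lambda^2$ is concave on our range, so the jumps increase its integral. Hence
$$\frac d{d\tau}\E\Lambda^2\ge\E[|q|^2\Lambda]-\frac m\tau\mathcal N-C\int|\mathcal S|L^4 .$$
Also $\E[b^2L^2]\lesssim N\E b^2+1/\tau$ by \eqref{tails}. We conclude that
\begin{equation}\label{fisher}
\int\E B^2\,d\tau\lesssim T_1,\qquad\int\E[B^2L^2]\,d\tau\lesssim NT_1,\qquad\int\E[B^2L]\,d\tau\lesssim\sqrt N\,T_1 .
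\end{equation}

\emph{Step 3: counting sheets.} Define
$$h(a)=\int_{\R^d}\rho_a\log\rho_a-\int_\Sigma P\log P+\E\log a,\qquad\mathfrak f=\log(2+\tau\E B^2).$$
Then $\int\mathfrak f\,dT\lesssim T_1$. We need three bounds on $h$.

First, $h(R)=\mathcal N+\int\rho_R\log(R^d\rho_R)$. As $\rho_R\lesssim R^{-d}$ and $\E|X|^2\lesssim NR^2$, we have
$$\mathcal N-C\log N\le h(R)\le\mathcal N+C.$$

Second, $a\,\partial_ah=\E[1-|\av Z|^2]$. Here $\av Z=\av W+a\av{q+H}$ and $\E|W|^2=\E1$. Hence $-C\min\{1,a(\E B^2)^{1/2}\}\le a\,\partial_ah\le2$. In particular $h(a)\le\mathcal N+C\mathfrak f$ for $a\le R$.

Third, divide $\R^d$ into cubes of diameter $\ell$, and let $\mathcal C$ be the cube containing $X$. Normalize $P$ for a moment, and let $\mathsf H$ be the Shannon entropy of $\mathcal C$. Then $-\int P\log P\le\mathsf H+\E\log|\Sigma\cap\mathcal C|$. Also $-\int\rho_\ell\log\rho_\ell\ge\mathsf H+d\log\ell-C$, because $\mathcal C$ has bounded entropy given $Y$. Since $|\Sigma\cap B_\ell(x)|\lesssim\ell^m\tau b^2(x)$, Jensen's inequality gives $h(\ell)\lesssim\mathfrak f$.

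\emph{Step 4: conclusion.} Let $\mathcal H(T)=\int_\ell^Rc(a)h(a)\,da/a$, with $c$ as in Lemma \ref{entropy}. Let $f_a(x)$ be the mean of $\log\rho_a(x-aZ)$ over $Z$. By \eqref{Lam} and \eqref{mom}, $|f_a-\log P+\log a|\lesssim L^2$ on $\Sigma$, and $|\nabla f_a|\lesssim L/a$ within distance $a$ of $\Sigma$. For $a\ge\ell$ we thus have
\begin{align*}
\partial_\tau h(a)&=\int(\mathcal AP+\mathcal S)(f_a-\log P+\log a)\\
&\ge\E\big[|q|^2-q\cdot\nabla\log\rho_a\big]-C\frac\ell a\E[b^2L]-C\int|\mathcal S|L^2 .
\end{align*}
The motion of the upper limit adds $h(R)$ to $\mathcal H'(T)$. The motion of $\ell$ subtracts $\beta$ times an average of $h$ over $[\ell,N^{1/\delta}\ell]$, which is at most $C(\mathfrak f+\log N)$. At $T=T_1$, $P$ is a multiple of $\Phi$, and the lower area bound gives $h(a)\ge-C\E L\ge-C\sqrt N$. Lemma \ref{entropy} and \eqref{fisher} now yield
$$\gamma T(\mathcal N+C\mathfrak f)\ge\mathcal H(T)\ge\int_{T_1}^T\mathcal N\,dT'-C\sqrt N\,T_1 .$$
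Put $I(T)=\int_{T_1}^T(\mathcal N+C\mathfrak f)\,dT'$. Then $\gamma TI'\ge I-C\sqrt NT_1$. For $T\ge2T_1$ we have $I\ge NT_1/2$. Since $\gamma<1/3$, it follows that $TI'\ge3I$ there, once $N$ is large. Hence
$$\frac{n^3}{16}NT_1\le I(nT_1)\le12n^2NT_1 .$$
This is false for $n=200$. \qed

\section{Proof of Theorem \ref{main}}

Let $3\le d\le7$. The only stable constants are $\pm1$. Suppose that $u$ is stable and is neither constant nor a layer. Let $\Sigma$ be the hypersurface constructed in Section 3, and assume $0\in\Sigma$. Constants may now depend on $u$. By Proposition \ref{area}, \eqref{decay}, \eqref{comp}, \eqref{unw} and H\"older's inequality, all balls of radius $r\ge1$ satisfy
\begin{equation}\label{bds}
|\Sigma\cap B_r|+\mu(B_r)\lesssim r^m,\qquad\int_{\Sigma\cap B_r}(|A|^2+\varrho^{-1-2s})\lesssim r^{m-2},\qquad\int_{\Sigma\cap B_r}|H|\lesssim r^{m-1-\gamma}.
\end{equation}

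We use two known results, both for $m\le6$.
\begin{itemize}
\item (Wickramasekera \cite{Wi}.) Consider a stationary integral $m$-varifold in $\R^{m+1}$ whose regular part is stable. Suppose that no tangent cone is supported on three or more half-hyperplanes with a common boundary. Then its support is a smooth embedded hypersurface. (By the Hopf lemma, the condition on tangent cones implies the structural hypothesis of \cite{Wi}.)
\item (Schoen--Simon \cite{SS}.) A smooth, properly embedded, stable minimal hypersurface of $\R^{m+1}$ with Euclidean area growth is a union of parallel hyperplanes.
\end{itemize}

\begin{lemma}\label{flat}
Let $x_j\in\Sigma$ and $r_j\to\infty$. A subsequence of $\Sigma_j=(\Sigma-x_j)/r_j$ converges, as varifolds and locally in Hausdorff distance, to a finite union of parallel hyperplanes with integer multiplicities. If $\varrho(x_j)=O(r_j)$, the three measures of Lemma \ref{disc}(b) have the same limit as $\nu\otimes\nu\,\mathcal H^m\lfloor\Sigma_j$.
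\end{lemma}

\begin{proof}
By \eqref{bds} and Allard's compactness theorem \cite{Al}, there is a stationary integral limit. The lower area bound gives Hausdorff convergence. If $\varrho(x_j)/r_j\to\infty$, the limit is a hyperplane by (i). So assume $\varrho(x_j)=O(r_j)$.

For any fixed $K_0$, the region $\{\varrho\le K_0\}$ carries no mass in the limit, by \eqref{bds} and \eqref{gap}. Elsewhere $\Sigma$ and $\{u=0\}$ are locally graphs that differ by $O(K_0^{-\sigma})$ in the scaled $W^{1,2}$ norm. This proves the last assertion.

On a regular piece $M$ of multiplicity $k$, the limit of $\bS$ is therefore $kc_*\nu\otimes\nu\,\mathcal H^m\lfloor M$. Its curl is $kc_*(\nu_j\nabla_l\nu_i-\nu_l\nabla_j\nu_i)\mathcal H^m\lfloor M$. The left side of \eqref{S2} is convex and $1$-homogeneous in $(\curl\bS,w)$, hence lower semicontinuous. Taking $\eta$ with vanishing normal derivative on $M$, we get $\int_M|A|^2\eta^2\le\int_M|\nabla\eta|^2$.

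Suppose a tangent cone is supported on three or more half-hyperplanes with a common edge. It is itself a limit of rescalings $\Sigma_j$. Lemma \ref{glaeser}, with the weight $e^{-|x|}$ on $\Sigma_j$, gives functions $B^*$ which are bounded in $L^2(\Sigma_j\cap B_1)$. Take about $\rho^{1-m}$ disjoint balls of radius $\rho$ centered on the edge. For large $j$, each contains two subsets of $\Sigma_j$ of area $\gtrsim\rho^m$, whose normal lines make a definite angle. On one of them $B^*\gtrsim1/\rho$. So $\int(B^*)^2\gtrsim1/\rho$, which is impossible for small $\rho$. The two quoted results finish the proof.
\end{proof}

By \eqref{bds} and the monotonicity formula, $r^{-m}|\Sigma\cap B_r|$ has a limit as $r\to\infty$. So the blow-downs at the origin are cones. Each is therefore a single hyperplane, with a fixed multiplicity $k\ge1$.

\begin{lemma}\label{lin}
Let $R\to\infty$ along a sequence, with $R^\beta\le h=o(R)$. Suppose that, after rotations, $\Sigma\cap B_{\rho R}\subset\{|x_d|\le C(\rho)h\}$ for each $\rho$ and all large $R$. Then, locally at scale $R$ and up to sets of measure $o(R^m)$, $\Sigma$ consists of $k$ graphs $g_1<\dots<g_k$. Along a subsequence,
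$$g_i(R\,\cdot)/h\to G_i\quad\text{in }L^1_{\rm loc}(\R^m),\qquad G_i\in W^{1,2}_{\rm loc}.$$
Let $Y_i=\nabla g_i/\sqrt{1+|\nabla g_i|^2}$. The distributions $R^2h^{-1}(\dv Y_i)(R\,\cdot)$ converge to $\Delta G_i$. Locally, each is the sum of a measure of mass $o(1)$ and a function which is $O(R^\beta/h)$ in $L^{1+1/(2s)}$.
\end{lemma}

\begin{proof}
We work in a fixed multiple of $B_R$ and then take a diagonal sequence. Put $\eps=h/R$ and $\nu'=(\nu_1,\dots,\nu_m)$. The first variation along a cutoff of $x_de_d$, together with \eqref{bds}, gives $\int|\nu'|^2\lesssim\eps^2R^m$. We claim that
\begin{equation}\label{tilt}
|\Sigma\cap\{|\nu'|\ge1/2\}|=o(\eps^2R^m).
\end{equation}
Fix a small $\eta>0$. By Lemma \ref{flat} there is $r_0$ with the following property. In each ball of radius $r\ge r_0$ centered on $\Sigma$, the normal line is within $\eta$ of a dominant direction, outside a set of area $\eta r^m$. The dominant directions at comparable radii differ by $O(\eta)$.

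Let $|\nu'(x)|\ge1/2$ and $\varrho(x)\ge Cr_0$. The dominant direction around $x$ has $|\nu'|\ge2/5$ at radius $r_0$, and is nearly vertical at radius $R$. So for some $r$ it has $1/5\le|\nu'|\le1/3$ at both radii $r$ and $5r$. Then
$$|\Sigma\cap B_{5r}(x)\cap\{|\nu'|\ge1/2\}|\lesssim\eta\int_{\Sigma\cap B_r(x)}|\nu'|^2.$$
By Vitali's lemma, such points $x$ have total area $\lesssim\eta\eps^2R^m$. The set $\{\varrho\le Cr_0\}$ has area $O(R^{m-2})=o(\eps^2R^m)$. This proves \eqref{tilt}.

By the coarea formula there is a regular value $t\in(1/2,3/4)$ such that $\Gamma=\{|\nu'|=t\}$ has
$$\mathcal H^{m-1}(\Gamma)\lesssim\int_{\{|\nu'|\ge1/2\}}|A|=o(\eps R^{m-1}).$$
Away from the projection of $\Gamma$, the set $\Sigma\cap\{|\nu'|<t\}$ is a locally constant number of ordered graphs. This number has total variation $o(R^{m-1})$. So, after rescaling, it tends to $k$ in $L^1$. Put $g_i=0$ where there are fewer than $i$ graphs. The jump part of $Dg_i$ has mass $o(hR^{m-1})$, and $\int|\nabla g_i|^2\lesssim\eps^2R^m$. This gives the compactness, and also $\eps^{-1}Y_i(R\,\cdot)\rightharpoonup\nabla G_i$. The singular part of $\dv Y_i$ has mass $\lesssim\mathcal H^{m-1}(\Gamma)$, and its regular part is bounded by $|H|\lesssim\varrho^{-2s}$. Now use \eqref{bds}.
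\end{proof}

\begin{lemma}\label{height}
After a rotation, $\Sigma\subset\{|x_d|\le C(1+|x|)^\beta\}$. Moreover $k\ge2$.
\end{lemma}

\begin{proof}
Let $\mathfrak h(r)=\inf_{|e|=1}\sup_{\Sigma\cap B_r}|e\cdot x|$. We know that $\mathfrak h(r)=o(r)$. For large $r$, the optimal directions at radii $r$ and $2r$ differ by $O(\mathfrak h(2r)/r)$. So for the first claim it suffices to show that $\mathfrak h(r)\lesssim r^\beta$.

Suppose not. Let $R=R_j$ maximize $\mathfrak h(r)/(r^\beta+r/j)$ over $r\ge1$, up to a factor $2$, and put $h=\mathfrak h(R)$. Then $R\to\infty$, $h/R^\beta\to\infty$, and $\mathfrak h(\rho R)\le2h\max\{\rho^\beta,\rho\}$ for $\rho R\ge1$. Apply Lemma \ref{lin} in the optimal frame for $B_R$. The $G_i$ are harmonic and ordered. They vanish at $0$ and are $O(|x|\log|x|)$ at infinity. Hence they all equal one linear function $G$. So $f=x_d-(h/R)G(x')$ satisfies $\int_{\Sigma\cap B_{2R}}|f|=o(hR^m)$.

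The vector field used for \eqref{mon}, with the convex weight $|f|$, gives for $x\in\Sigma$ and $r\ge1$
$$r\frac d{dr}\Big(r^{-m}\int_\Sigma\zeta(|y-x|/r)|f|\Big)\ge-Cr^{-\gamma}(|f(x)|+r).$$
We integrate from a large fixed radius to $R$. For $x\in\Sigma\cap B_R$ we get $|f(x)|\lesssim o(h)+R^\beta=o(h)$. This contradicts the definition of $h$.

Suppose $k=1$. By Lemmas \ref{flat} and \ref{dens}, the blow-down of $\mu$ is $2\mathcal H^m\lfloor\{x_d=0\}$, and $\T$ blows down to this hyperplane. By Lemma \ref{lin}, most vertical lines cross $\Sigma$ once. Away from $\T$, the function defining $\Sigma$ has the sign of $u$. So $u$ blows down to $\pm\sign x_d$, and $\int_{B_R}(|V|\mp\partial_du)=o(R^m)$. Lemma \ref{reg} then gives $\varrho\equiv\infty$, a contradiction.
\end{proof}

We now apply Lemma \ref{lin} with $h=R^\beta$, so that $h^{1+2s}=R^2$. We obtain functions $G_1\le\dots\le G_k$ with $|G_i|\lesssim|x|^\beta$. Put $v_i=G_{i+1}-G_i$ and $\lambda_s=2C(1,s)/(sc_*)$.

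\begin{lemma}\label{toda}
We have $v_i>0$ a.e., $\Delta G_i\in L^1_{\rm loc}$, and
\begin{gather}
\Delta G_i=\lambda_s\sum_{l\ne i}(-1)^{i-l+1}\frac{\sign(i-l)}{|G_i-G_l|^{2s}},\label{sys}\\
\frac{8s\lambda_s}k\sum_{i<k}\int v_i^{-1-2s}\varphi^2\le\int|\nabla\varphi|^2\qquad\text{for }\varphi\in C_c^1(\R^m).\label{syst}
\end{gather}
\end{lemma}

\begin{proof}
By (i), the distance between consecutive graphs is $\gtrsim\varrho$. So \eqref{bds} and Fatou's lemma give $v_i^{-1-2s}\in L^1_{\rm loc}$.

We look at the scale $h$. Along a subsequence, for a.e.\ $x'$, the surfaces $(\Sigma-(Rx',0))/h$ converge with multiplicity one to the distinct hyperplanes $\{x_d=z_i\}$, where $z_i=G_i(x')$. This follows by averaging the convergence in Lemma \ref{lin} over discs of radius $K_0h$, for each $K_0$. Fix such an $x'$.

In this region $\varrho=O(h)$. By Lemmas \ref{flat} and \ref{dens}, the rescaled $\T$ converges to the same hyperplanes. The rescaled $u$ converges to a step function with values $\pm1$, which jumps at each $z_i$. Lemma \ref{reg} applies near each hyperplane. So the balls of radius $c(x')h$ centered there are $\eps_0$-graphical in the directions $\pm e_d$.

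By \eqref{ext} and dominated convergence, $h^{2s}\bT_{dd}$ converges between the hyperplanes. The limit is the corresponding tensor of the step function, without the term $F$. For a smooth function $v$ of one variable, \eqref{stress} says that this tensor has derivative $v'\LL v$. Smooth the jumps, and note that $\LL\sign z=s^{-1}C(1,s)|z|^{-2s}\sign z$. A single smoothed jump has $\int v'\LL v=0$. Hence the limit is constant between the hyperplanes, and its increment across $z_i$ is
$$\frac{2C(1,s)}s\sum_{l\ne i}(-1)^{i-l}\frac{\sign(i-l)}{|z_i-z_l|^{2s}}=:-c_*\mathsf F_i(x').$$
Note that $\mathsf F_i$ is the right side of \eqref{sys}.

Let $\psi$ be a standard mollifier on $\R^m$ of radius $K_0h$. Integrate $(\dv\bT)_d=0$ against $\psi(Rx'-\cdot)$ over a horizontal slab containing only the $i$-th sheet. By \eqref{fluxeq} and the construction of $\Sigma$, the vertical integral of $(\bT_{dl})_{l\le m}$ equals $c_*Y_i$, up to an error $C(x')h^{-\sigma}$ in the mean. Thus
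$$\limsup\big|h^{2s}(\psi*\dv Y_i)(Rx')-\mathsf F_i(x')\big|\le C(x')/K_0 .$$
By Lemma \ref{lin}, the functions $h^{2s}(\psi*\dv Y_i)(R\,\cdot)$ are locally equi-integrable and converge weakly to $\Delta G_i$. Letting $K_0\to\infty$ proves \eqref{sys}.

For \eqref{syst}, use \eqref{S1} with $\eta=|\varphi(x'/R)|\chi(|x_d|/R)$ and divide by $R^{m-2}$. The right side tends to $kc_*\int|\nabla\varphi|^2$. On the left, keep only the pairs $(x,y)$ which lie near two consecutive sheets, and use $\mathsf d\ge-2V(x)\cdot V(y)$. At scale $h$, $V$ converges to $\pm2e_d\mathcal H^m$ on the hyperplanes, with alternating signs. Also $\int_{\R^m}K(z',z)\,dz'=C(1,s)|z|^{-1-2s}$. Counting both orders of $(x,y)$, Fatou's lemma gives the lower bound $16\,C(1,s)\sum_i\int v_i^{-1-2s}\varphi^2$. This is \eqref{syst}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $v=G_k-G_1=\sum v_i$ and $\mathcal W=\frac{8s\lambda_s}k\sum v_i^{-1-2s}$. For $i=1$ and $i=k$, the sums in \eqref{sys} alternate and have decreasing terms. Chebyshev's sum inequality gives $v\sum v_i^{-1-2s}\ge(k-1)\sum v_i^{-2s}$. Since $k\ge2$, we obtain
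$$\Delta v\le\lambda_s(v_1^{-2s}+v_{k-1}^{-2s})\le\frac{\mathcal Wv}{2s}.$$
Applying this to $\log(v+\eps)$ and letting $\eps\to0$, we get in the sense of distributions
$$\Delta\log v+|\nabla\log v|^2\le\frac{\mathcal W}{2s}.$$

Write the mean of $\log v$ over $\{|x|=e^t\}$ as $\beta t+f(t)$. We have $v\lesssim|x|^\beta$, and \eqref{syst} gives $\int_{B'_r}v^{-1-2s}\lesssim r^{m-2}$. Hence $\int_t^{t+1}|f|$ is bounded. Let $\phi(t)=\phi_0(t/T)$, with $0\ne\phi_0\in C_c^\infty(1,2)$. Test the last inequality with $|x|^{2-m}\phi(\log|x|)^2$, and \eqref{syst} with $|x|^{1-m/2}\phi(\log|x|)$. This gives
$$\int\big(f''+(m-2)(\beta+f')+(\beta+f')^2\big)\phi^2dt\le\frac1{2s}\int\Big(\frac{m-2}2\phi-\phi'\Big)^2dt .$$
Discard $f'^2$. The terms which are linear in $f$ stay bounded as $T\to\infty$, after integration by parts. Dividing by $\int\phi^2$ and using $2s\beta=2-\beta$, we find
$$(2-\beta)(\beta+m-2)\le\frac{(m-2)^2}4 .$$
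The left side exceeds $m-2$. The right side is at most $m-2$, because $2\le m\le6$. This contradiction proves the theorem.
\end{proof}

\section{Appendix: Proof of Theorem \ref{mono}}

We use a known reduction; compare the appendix of \cite{GL}. Since $\partial_{x_d}u>0$, the solution is stable. Its limits $u^\pm$ as $x_d\to\pm\infty$ are stable solutions in $\R^{d-1}$. By Theorem \ref{main}, $u^+$ is a layer or $1$, and $u^-$ is a layer or $-1$.

Let $v$, with $|v|\le1$, minimize the energy in a ball $B$ among the functions equal to $u$ outside $B$. Then $v$ is continuous, solves the equation in $B$, and satisfies $|v|<1$. If $u^+$ is a layer, translate it until it exceeds $v$ on $\overline B$, and slide it back. Since $u<u^+$, the strong maximum principle excludes a contact. So $v<u^+$ in all cases, and likewise $v>u^-$. It follows that $u(\cdot-te_d)<v<u(\cdot+te_d)$ for large $t$. Sliding $t$ to zero gives $v=u$. Thus $u$ is a global minimizer. If it had no zero, all translates of a suitable layer would lie on one side of it, by \eqref{kato}, and it would be constant; so we may assume $u(0)=0$.

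By \cite{SV12,SV14}, a sequence of blow-downs of $\{u>0\}$ converges to a nontrivial perimeter minimizer, and the zero sets converge locally uniformly to its boundary. The limit set is preserved by upward translations. Since $d\le8$, it is a half-space; see \cite[Chapter 17]{Gi} and \cite{Sa09}. For $1/2<s<1$, a global minimizer whose zero set is asymptotically flat along a sequence of scales is $1$-D \cite[Theorem 1.1]{Sa16}. Hence $u$ is a layer. \qed

\end{document}
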